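\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\Col}{\mathcal C}
\newcommand{\Ui}{\mathbf U}
\newcommand{\Web}{\mathbf{Web}}
\newcommand{\Rep}{\mathbf{Rep}}
\newcommand{\Fund}{\mathbf{FundRep}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cu}{\mathrm{cup}}
\newcommand{\ca}{\mathrm{cap}}
\newcommand{\gS}{\mathsf S}
\newcommand{\ot}{\otimes}
\newcommand{\vx}[1]{\langle #1\rangle}

\title{Integral webs in types $B$ and $D$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give generators and relations, over $\Z[q^{\pm1}]$, for the monoidal categories generated by the spin representation of $U_q(\mathfrak{so}_{2n+1})$ and by the half-spin representations of $U_q(\mathfrak{so}_{2n})$. They remain valid under every specialization. Whenever the quantum dimension of the spin representation is invertible, the presentation extends to all fundamental representations and, over a field, describes all tilting modules. This extends the type $B$ theorem of Bodish--Elias--Rose from $\mathbb C(q)$ to roots of unity and positive characteristic, and solves Kuperberg's spider problem in type $D$.
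\end{abstract}

\maketitle

\section{Introduction}

Kuperberg \cite{Kup} asked for a presentation of the category of tensor products of fundamental representations of a quantum group $U_q(\g)$, and found one in rank at most two. His problem was solved in type $A$ in \cite{CKM}, in type $C$ in \cite{BERT}, and in type $B$ by Bodish, Elias and Rose \cite{BER}. The type $B$ theorem is stated over $\mathbb C(q)$, and its proof depends on semisimplicity. Its authors ask in \cite[\S1.5]{BER} for an integral version that describes tilting modules. As far as we know, type $D$ was open in general even over $\mathbb C(q)$. We treat both questions by one argument.

Let $\g$ be $\mathfrak{so}_{2n+1}$ with $n\ge1$ (type $B$) or $\mathfrak{so}_{2n}$ with $n\ge2$ (type $D$). Let $A=\Z[q^{\pm1}]$, and let $R$ be any commutative $A$-algebra. We write $[k]=(v^k-v^{-k})/(v-v^{-1})$ and use the following notation.
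\[
\begin{array}{c|c|c|c|c|c}
 & v & w_j & \theta_j & d_n & \Col\\ \hline
B & -q^2 & q^{-1}v^j & (qv^j-q^{-1}v^{-j})/(q^2-q^{-2}) & \prod_{j=1}^n(w_j+w_j^{-1}) & 0\\
D & -q & v^{j-1} & [j] & \prod_{j=2}^n(w_j+w_j^{-1}) & \Z/2
\end{array}
\]
Elements of the group $\Col$ are \emph{colors}; they index the (half-)spin representations and can be ignored in type $B$. Up to sign, $d_n$ is the quantum dimension of these representations. For $k\in\Z$ and $p\in\Col$, put $\pi(k,p)=0$ if $k=p$ in $\Col$, and $\pi(k,p)=1$ otherwise. Define polynomials $P_k=P^p_k(H)$ by $P_k=0$ for $k<0$, $P_0=1$, and
\begin{equation}\label{eq:P}
[k+1]P_{k+1}=\begin{cases}(H-\theta_k)P_k&\text{in type }B,\\ HP_k-(1-\pi(k,p))[k]P_{k-1}&\text{in type }D.\end{cases}
\end{equation}
Let $\Ui$ be the $\Q(q)$-algebra with generators $H_1,H_2$ and relations
\begin{equation}\label{eq:serre}
H_i^2H_j-[2]H_iH_jH_i+H_jH_i^2=H_j\qquad(i\ne j).
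\end{equation}
For $(p_1,p_2)\in\Col^2$, set
\begin{align*}
\Delta(a,b,c)&=P_a^{p_1+b}(H_1)\,P_b^{p_2+c}(H_2)\,P_c^{p_1}(H_1),\\
\nabla(x,y,z)&=P_x^{p_2+y}(H_2)\,P_y^{p_1+z}(H_1)\,P_z^{p_2}(H_2).
\end{align*}
Proposition \ref{prop:coeff} shows that there are unique expansions
\begin{equation}\label{eq:coeff}
P^p_aP^p_c=\sum_k m_{ac}^kP^p_k,\qquad
\Delta(a,b,c)=\sum_{x\le y\le a+c,\ x+z\le b}C_{abc}^{xyz}\,\nabla(x,y,z),
\end{equation}
and computes their coefficients, which lie in $A$ and do not depend on $n$.

\begin{defn}\label{def:web}
The strict $R$-linear monoidal category $\Web_R(\g)$ has generating objects $\gS^\mu$ for $\mu\in\Col$, and generating morphisms
\[
\cu\colon\varnothing\to\gS^\mu\ot\gS^{\mu+n},\qquad
\ca\colon\gS^\mu\ot\gS^{\mu+n}\to\varnothing,\qquad
X^{(k)}\colon\gS^\mu\ot\gS^\nu\to\gS^{\mu+k}\ot\gS^{\nu+k}.
\]
The four-valent \emph{vertex} $X^{(k)}$ is a generator when both $k$ and its \emph{dual label}
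\[
k^\vee=n-k-\pi(k,\mu+\nu)
\]
are nonnegative, and is zero otherwise. We write $X_i^{(k)}$ for a vertex on strands $i,i+1$. The following relations are imposed for all colorings and all $0\le a,b,c,k\le n$:
\begin{gather}
(\ca\ot1)(1\ot\cu)=1=(1\ot\ca)(\cu\ot1),\qquad X^{(0)}=1\ot 1,\label{eq:zig}\\
(X^{(k)}\ot1)(1\ot\cu)=(1\ot X^{(k^\vee)})(\cu\ot1),\label{eq:rot}\\
\ca\circ\cu=d_n,\qquad X^{(k)}\circ\cu=P_k^n(\theta_n)\,\cu,\label{eq:mono}\\
X^{(a)}X^{(c)}=\textstyle\sum_k m_{ac}^kX^{(k)},\label{eq:bi}\\
X_1^{(a)}X_2^{(b)}X_1^{(c)}=\textstyle\sum C_{abc}^{xyz}\,X_2^{(x)}X_1^{(y)}X_2^{(z)},\label{eq:tri}
\end{gather}
together with the mirror image of \eqref{eq:tri}. In \eqref{eq:bi} and \eqref{eq:tri}, the parameters $p$ and $p_i$ are the sums of adjacent colors in the source. We will see that $P_k^n(\theta_n)\in A$.
\end{defn}

Relation \eqref{eq:rot} rotates a vertex by a quarter turn. Four rotations return it to itself, so $\Web_R(\g)$ is pivotal. The remaining relations concern faces with at most three sides.

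Suppose that $d_n$ is invertible in $R$. For each fundamental weight $\varpi_r$ other than the spin weights, \S\ref{sec:end} gives an explicit combination $e_r$ of vertices on $\gS^0\ot\gS^{n-r}$. Let $\Web_R^+(\g)$ be obtained by adjoining objects $\mathsf V_r$ and trivalent vertices $\mathrm{pr}_r\colon\gS^0\ot\gS^{n-r}\rightleftarrows\mathsf V_r\colon\mathrm{in}_r$, subject to
\[
\mathrm{pr}_r\circ\mathrm{in}_r=1,\qquad\mathrm{in}_r\circ\mathrm{pr}_r=e_r.
\]
Write $\Rep_R$ for the category of weight-graded modules over Lusztig's integral form, specialized to $R$. Write $\Fund_R$ for its full subcategory of tensor products of fundamental Weyl modules.

\begin{thm}\label{thm:main}
Let $\g$ be of type $B$ or $D$, and let $R$ be any commutative $\Z[q^{\pm1}]$-algebra.
\begin{enumerate}
\item There is a fully faithful monoidal functor $\varphi\colon\Web_R(\g)\to\Rep_R$ sending the $\gS^\mu$ to the (half-)spin representations.
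\item If $d_n$ is invertible in $R$, then $\varphi$ extends to a monoidal equivalence $\Web^+_R(\g)\to\Fund_R$.
\item If $R$ is a field and $d_n\neq0$, then the additive Karoubi envelope of $\Web_R(\g)$ is the category of tilting modules.
\end{enumerate}
\end{thm}

Part (1) has no hypothesis on $R$. For instance, it includes the spin groups over $\Z$ and in characteristic two. In type $B$, the ring $A[d_n^{-1}]$ of part (2) is the one proposed in \cite[\S1.5]{BER}. The proof also gives web bases of all morphism spaces, indexed by plane partitions (Theorem \ref{thm:basis}).

\begin{rem}\label{rem:generic}
If $R$ is a $\Q(q)$-algebra, the presentation simplifies. Put $H=X^{(1)}+\theta_0$. Then \eqref{eq:bi} and \eqref{eq:tri} can be replaced by the recursion \eqref{eq:P} for the $X^{(k)}$ and the cubic relations \eqref{eq:serre}. Indeed, these hold in $\Rep_R$ by \S\ref{sec:prelim}, and they imply the identities \eqref{eq:coeff}.
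\end{rem}

\subsection{Closed formulae in type $B$}
Define $f_r=\sum f_r^{ijk}u_1^iu_2^ju_3^k\in A[u_1,u_2,u_3]$ by $f_0=1$ and
\begin{equation}\label{eq:f}
\begin{split}
qf_{r+1}={}&v^r(u_1+q)(u_2+q)f_r(v^{-1}u_1,v^{-1}u_2,u_3)-u_1u_2f_r\\
&+v^{-r}(1+qu_3)f_r(u_1,u_2,vu_3).
\end{split}
\end{equation}
For example, $f_1=u_1+u_2+u_3+q+q^{-1}$.

\begin{thm}\label{thm:closed}
In type $B$, if $r=a+c-b\ge0$, then
\begin{equation}\label{eq:closed}
\Delta(a,b,c)=\sum_{i,j,k}f_r^{ijk}\,\nabla(b-a+i,\ a+c-k,\ b-c+j).
\end{equation}
In particular, $m_{ac}^{a+c-k}=f_{a+c}^{ack}$. Over any $R$, these identities and their mirror images can replace \eqref{eq:tri} in Definition \ref{def:web}.
\end{thm}

Along the way we prove the rotation conjecture of \cite[\S1.2]{BER}. Formula \eqref{eq:closed} corrects the triple product conjecture of \cite[\S1.5]{BER}, which fails for $n\ge4$; see Remark \ref{rem:conj}.

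Our results have three limitations. When $d_n$ is not invertible, we describe only the subcategory generated by spin representations. In type $D$, the integral coefficients $C_{abc}^{xyz}$ come from inverting an explicit triangular matrix, and we have no closed formula for them. Finally, our relations differ from those of \cite{BER}, and we do not claim that theirs suffice over $A[d_n^{-1}]$.

\subsection{Related work}
The operator $H$ below and its relations \eqref{eq:serre} are due to Wenzl \cite{Wen}, who described the centralizer algebras of spin tensor powers for generic $q$. The polynomials \eqref{eq:P} are the $\iota$divided powers of Bao--Wang \cite{BW} in type $D$, and the nonclassical ones of Bodish--Elias--Rose \cite{SLH,BER} in type $B$. The suggestion to use the latter as integral generators is made in \cite[\S1.5]{BER}. McNamara--Savage \cite{MS} construct a full functor from a spin Brauer category in both types. Bodish--Robert--Wagner \cite{BRW} give a state sum and skein relations for type $D$ webs.

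Comparing webs with dominant paths through leading terms goes back to \cite{KK}; see also \cite{Wes,Eli}. Fans of Dyck paths and staircase plane partitions index spin invariants in \cite{PPSS,HKP}. Our reduction of webs is modeled on the $Y$--$\Delta$ reduction of planar electrical networks \cite{CIM}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Spin representations}
The simple roots are $\alpha_t=\varepsilon_t-\varepsilon_{t+1}$ for $t<n$, together with $\alpha_n=\varepsilon_n$ in type $B$ and $\alpha_n=\varepsilon_{n-1}+\varepsilon_n$ in type $D$. The parameter at node $t$ is $q_t=-v$, except that $q_n=q$ in type $B$. The coproduct is
\[
E_t\mapsto E_t\ot K_t+1\ot E_t,\qquad F_t\mapsto F_t\ot1+K_t^{-1}\ot F_t.
\]

Let $S_n$ be the free $A$-module on columns of signs $s\in\{\pm\}^n$, where $s$ has weight $\frac12\sum s_t\varepsilon_t$. The operators $E_t$ and $F_t$ send a column to the column whose weight differs by $\alpha_t$ and $-\alpha_t$ respectively, or to zero if there is none. The color of a column is its number of minus signs, read in $\Col$. The columns of color $\mu$ span a (half-)spin Weyl module $S^\mu$.

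Thus $S_n^{\ot m}$ has a basis of $n\times m$ arrays of signs. We define operators by splitting off the top row, starting from $S_0=A$. A prime denotes the corresponding operator in rank $n-1$. In two adjacent columns, a row is \emph{active} if its two entries differ, and to \emph{flip} it is to exchange them. The \emph{parity} $p\in\Col$ of the two columns is their number of active rows, which is also the sum of their colors.

In rank zero put $H=\theta_0$ and $\cu=\ca=1$. In rank $n$, the operator $H$ on $\Q(q)\ot_AS_n^{\ot2}$ acts as $H'$ when the top row is inactive. On the top rows $(+-),(-+)$ it acts as
\[
\beta=\begin{pmatrix}vH'&1\\1&v^{-1}H'\end{pmatrix}.
\]
Also put
\[
\cu=\big(w_n(+-)+(-+)\big)\ot\cu',\qquad\ca=\big((+-)^*+w_n^{-1}(-+)^*\big)\ot\ca'.
\]
The colored cups and caps are the components of these maps. On three columns, write $H_1=H\ot1$ and $H_2=1\ot H$. On the top rows $(+--),(-+-),(--+)$ they act as
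\begin{equation}\label{eq:beta}
\beta_1=\begin{pmatrix}vH_1'&1&0\\1&v^{-1}H_1'&0\\0&0&H_1'\end{pmatrix},\qquad
\beta_2=\begin{pmatrix}H_2'&0&0\\0&vH_2'&1\\0&1&v^{-1}H_2'\end{pmatrix}.
\end{equation}

The next two lemmas are direct computations, carried out in Appendix \ref{app}.

\begin{lem}\label{lem:H}
The maps $H$, $\cu$ and $\ca$ are $U_q(\g)$-linear, and $H\circ\cu=\theta_n\cu$ in every rank. If any two elements $H_1',H_2'$ satisfy \eqref{eq:serre}, then so do $\beta_1,\beta_2$. In every rank, $H_1,H_2$ satisfy \eqref{eq:serre}.
\end{lem}

Let $X^{(k)}$ act as $P_k^p(H)$ on the part of $S_n^{\ot2}$ of parity $p$. In rank zero, \eqref{eq:P} gives $X^{(k)}=\delta_{k,0}$. On an inactive top row, $X^{(k)}$ acts as $X'^{(k)}$.

\begin{lem}\label{lem:row}
Write $P_j=P_j^{p+1}(H')$. As an identity of polynomials in $H'$,
\[
P_k^p(\beta)=\begin{pmatrix}D_+&P_{k-1}\\P_{k-1}&D_-\end{pmatrix},\qquad
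D_\pm=\begin{cases}v^{\pm k}(P_k+q^{\mp1}P_{k-1})&\text{in type }B,\\ v^{\pm k}\big(P_k+(1-\pi(k,p))v^{\mp1}P_{k-2}\big)&\text{in type }D.\end{cases}
\]
\end{lem}

Induction on the rank now gives the following.

\begin{cor}\label{cor:flip}
The matrix of $X^{(k)}$ has entries in $A$. It sends an array to a combination of arrays obtained by flipping at most $k$ active rows, and the number of flips equals $k$ in $\Col$. The coefficient for flipping any $k$ given active rows is a power of $v$. \qed
\end{cor}

In particular, $P_k^n(\theta_n)\in A$, because it is the eigenvalue of $X^{(k)}$ on $\cu$.

\subsection{The structure constants}
Let $\Ui_{s,t}$ be the span of the words with at most $s$ letters $H_1$ and at most $t$ letters $H_2$.

\begin{prop}\label{prop:coeff}
Fix $(p_1,p_2)$. The $\nabla(x,y,z)$ with $0\le x\le y\le s$, $z\geq0$ and $x+z\le t$ form a basis of $\Ui_{s,t}$. The coefficients in \eqref{eq:coeff} lie in $A$. In type $B$, the space $\Ui_{N,N}$ acts faithfully on $\Q(q)\ot_A S_N^{\ot3}$.
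\end{prop}

\begin{proof}
In the associated bigraded algebra, \eqref{eq:serre} says that $G=H_1H_2-vH_2H_1$ commutes with $H_1$ and $H_2$ up to powers of $v$. That algebra is therefore spanned by the $H_2^iG^jH_1^k$, and its piece of bidegree $(s',t')$ has dimension at most $\min(s',t')+1$. Hence $\dim\Ui_{s,t}$ is at most the number of triples in the statement.

Given such a triple, put $u=\min(y-x,z)$. Let $\ell_{xyz}$ be the matrix entry on $S_N^{\ot3}$ between two arrays whose rows change as follows:
\begin{align*}
x\text{ rows }&(-++)\mapsto(++-),& u\text{ rows }&(--+)\mapsto(+--),\\
y-x-u\text{ rows }&(-++)\mapsto(+-+),& z-u\text{ rows }&(--+)\mapsto(-+-).
\end{align*}
This uses $\max(y,x+z)$ rows. All other rows are unchanged. In type $D$ we choose one of them so that the initial array has parities $(p_1,p_2)$. Thus $N=\max(s,t)$ suffices in type $B$, and one more row suffices in type $D$.

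On the initial array, $\nabla(x',y',z')$ acts as $X_2^{(x')}X_1^{(y')}X_2^{(z')}$. Suppose that $\ell_{xyz}$ is nonzero on it. The first column changes in $y$ rows and the third in $x+z$ rows, so $y'\ge y$ and $x'+z'\ge x+z$. A row $(-++)$ is inactive for the factor applied first, so $x'\ge x$. If all three are equalities, then the rows flipped by each factor are forced, and the entry is a power of $v$ by Corollary \ref{cor:flip}.

So the matrix $\big(\ell_{xyz}(\nabla(x',y',z'))\big)$ is triangular with entries in $A$ and units on the diagonal. This proves independence, hence the basis claim, and also faithfulness. The $C_{abc}^{xyz}$ are obtained by applying the inverse matrix to the vector $\big(\ell_{xyz}(\Delta(a,b,c))\big)$, which has entries in $A$. The $m_{ac}^k$ are the case $b=0$.
\end{proof}

In type $D$ the algebra $\Ui$ is $\Col^2$-graded, so only terms with $y=a+c$ and $x+z=b$ in $\Col$ occur in \eqref{eq:coeff}. Thus the two sides of \eqref{eq:tri} have the same target. The same holds for \eqref{eq:bi}.

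\section{Outline of the proof}

\subsection{Step 1: Construct the functor}
Only \eqref{eq:rot} still needs checking. We do this one row at a time in \S\ref{sec:functor}.

\subsection{Step 2: Reduce to staircase webs}
In \S\ref{sec:ladder} we rewrite every web with empty source in terms of webs of one fixed shape, whose labels form a plane partition. No division is used.

\subsection{Step 3: Compare leading terms}
In \S\ref{sec:ff} we show that the leading term of an invariant vector is a dominant path, over any $R$. Each dominant path is the leading term of exactly one of our webs, with unit coefficient. This gives fullness and faithfulness together.

\subsection{Step 4: Split idempotents}
The other fundamental representations are added in \S\ref{sec:end}.

\section{The functor}\label{sec:functor}

\begin{lem}\label{lem:rot}
In every rank, the operator $X^{(k)}$ vanishes when $k^\vee<0$, and \eqref{eq:rot} holds.
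\end{lem}

\begin{proof}
Write $\vx{k,l}$ for the restriction of $X^{(k)}$ to the parity for which $k^\vee=l$. Thus $k+l=n$, or possibly $k+l=n-1$ in type $D$. By Lemma \ref{lem:row}, the operator $\vx{k,l}$ acts as $\vx{k,l-1}'$ on an inactive top row, and as $\vx{k-1,l}'$ when it flips the top row. Its remaining entries are
\[
D_\pm\vx{k,l}=\begin{cases}
v^{\pm k}\big(\vx{k,l-1}'+q^{\mp1}\vx{k-1,l}'\big)&\text{in type }B,\\
v^{\pm k}\big(\vx{k,l-2}'+v^{\mp1}\vx{k-2,l}'\big)&\text{in type $D$, if }k+l=n,\\
v^{\pm k}\vx{k,l}'&\text{in type $D$, if }k+l=n-1.
\end{cases}
\]
The second index never increases, and in rank zero only $\vx{0,0}$ is nonzero. This proves the first claim.

Put $\lambda(Y)=(Y\ot1)(1\ot\cu)$ and $\rho(Y)=(1\ot Y)(\cu\ot1)$. We prove $\lambda\vx{k,l}=\rho\vx{l,k}$ by induction on $n$; rank zero is clear. On inputs with top entry $+$, the two sides are
\begin{align*}
&w_n(++-)\ot\lambda'\vx{k,l-1}'+(+-+)\ot\lambda'D_+\vx{k,l}+(-++)\ot\lambda'\vx{k-1,l}',\\
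&w_n(++-)\ot\rho'\vx{l-1,k}'+w_n(+-+)\ot\rho'D_-\vx{l,k}+(-++)\ot\rho'\vx{l,k-1}'.
\end{align*}
On inputs with top entry $-$, they are
\begin{align*}
&w_n(+--)\ot\lambda'\vx{k-1,l}'+w_n(-+-)\ot\lambda'D_-\vx{k,l}+(--+)\ot\lambda'\vx{k,l-1}',\\
&w_n(+--)\ot\rho'\vx{l,k-1}'+(-+-)\ot\rho'D_+\vx{l,k}+(--+)\ot\rho'\vx{l-1,k}'.
\end{align*}
The outer terms agree by induction. In each of the three cases above, reversing all index pairs turns $D_+\vx{k,l}$ into $w_nD_-\vx{l,k}$. So the middle terms agree as well.
\end{proof}

\begin{thm}\label{thm:functor}
The matrices of \S\ref{sec:prelim} define a monoidal functor $\varphi\colon\Web_R(\g)\to\Rep_R$ with $\varphi(\gS^\mu)=R\ot_AS^\mu$.
\end{thm}

\begin{proof}
These matrices have entries in $A$ and are intertwiners over $\Q(q)$. They therefore commute with all divided powers over $A$, and so over $R$. It suffices to check the relations over $\Q(q)$.

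Relation \eqref{eq:zig} and the circle value are immediate row by row. For the circle in type $D$, note that $w_1=1$ and that the color determines the bottom sign from the others. The second relation of \eqref{eq:mono} follows from $H\circ\cu=\theta_n\cu$. Lemma \ref{lem:rot} gives \eqref{eq:rot}, and shows that the vertices declared to be zero do act by zero. Finally, \eqref{eq:bi}, \eqref{eq:tri} and its mirror image follow from \eqref{eq:coeff} and Lemma \ref{lem:H}.
\end{proof}

\section{Ladderization}\label{sec:ladder}

We now work in $\Web_R(\g)$. The only consequence of \eqref{eq:tri} and its mirror image that we use is
\begin{equation}\label{eq:T}
X_i^{(a)}X_{i\pm1}^{(b)}X_i^{(c)}\in\operatorname{span}\big\{X_{i\pm1}^{(x)}X_i^{(y)}X_{i\pm1}^{(z)}:x\le a+c\big\}.
\end{equation}
Rotation permutes the generating vertices, so each of them occurs on each side of \eqref{eq:rot}. By \eqref{eq:zig}, relation \eqref{eq:rot} also gives
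\begin{equation}\label{eq:caprot}
(\ca\ot1)(1\ot X^{(k)})=(1\ot\ca)(X^{(k^\vee)}\ot1),
\end{equation}
and it shows that a vertex with $k^\vee=0$ equals $\cu\circ\ca$.

Fix $m$. A \emph{Dyck path} is a function $h\colon\{0,\dots,2m\}\to\Z_{\ge0}$ with steps $\pm1$ and $h(0)=h(2m)=0$. The lowest one is $h_0(i)=(i\bmod2)$. A \emph{box} is a pair $(i,j)$ with $i\equiv j \pmod 2$ and $2\le j\le\min(i,2m-i)$. Order the boxes so that $(i,j)$ covers whichever of $(i\pm1,j-1)$ are boxes. Dyck paths correspond to order ideals by $h\mapsto\{(i,j):j\le h(i)\}$.

For a labeling $L$ of the boxes by $\{0,\dots,n\}$ and $\chi\in\Col^m$, define the \emph{staircase web}
\[
W(L,\chi)=\Big(\prod_{(i,j)}X_i^{(L(i,j))}\Big)\circ(\cu_{\chi_1}\ot\dots\ot\cu_{\chi_m}).
\]
Here $\chi_r$ is the color of the left end of the $r$-th cup, and smaller boxes act first. Incomparable boxes give commuting vertices, so this is well defined.

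Let $M_h$ be the span of the $W(L,\chi)$ with $L$ supported on the ideal of $h$. We regard it as a subspace of the direct sum of the morphism spaces over all boundary colorings. Write $X_iM$ for $\sum_kX_i^{(k)}M$. If $h'$ is obtained from $h$ by removing a box in column $i$, then $M_h=X_iM_{h'}$.

\begin{lem}\label{lem:stable}
If $0<i<2m$ and $h$ does not have a local minimum at $i$, then $X_iM_h\subset M_h$.
\end{lem}

\begin{proof}
Suppose first that $h$ has a peak at $i$. If $h(i)\ge2$, use \eqref{eq:bi}. If $h(i)=1$, then strands $i,i+1$ form a cup that meets no vertex, and we use \eqref{eq:mono}.

Otherwise we may assume by symmetry that $h(i-1)<h(i)<h(i+1)$. We induct on the number of boxes under $h$. Let $i'>i$ be the next peak, and remove its box to get $h'$. If $i'\ge i+2$, then $X_i$ commutes with $X_{i'}$, and induction applies to $h'$. So let $i'=i+1$. The values of $h'$ at $i-1,i,i+1,i+2$ are then $g,g+1,g,g+1$ for some $g\geq0$.

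If $g>0$, remove the box of $h'$ in column $i$ to get $h''$. This path is increasing at $i+1$. By \eqref{eq:T} and induction,
\[
X_iM_h=X_iX_{i+1}X_iM_{h''}\subset X_{i+1}X_iX_{i+1}M_{h''}\subset X_{i+1}X_iM_{h''}=M_h.
\]

If $g=0$, every web spanning $M_{h'}$ has a cup on strands $i,i+1$ that meets no vertex. We must then reduce $(X^{(a)}\ot1)(1\ot X^{(b)})(\cu\ot1)$. Apply \eqref{eq:rot}, then \eqref{eq:bi}, then \eqref{eq:rot} again. The result is a combination of webs $(1\ot X^{(k)})(\cu\ot1)$, possibly with the cup recolored. These lie in $X_{i+1}M_{h'}=M_h$.
\end{proof}

Call $(L,\chi)$ \emph{admissible} if $L$ is order-reversing, that is, a plane partition, and if $\chi_r=\chi_{r+1}$ whenever $L(2r,2)=n$.

\begin{thm}\label{thm:span}
Every morphism from $\varnothing$ to an object with $2m$ strands is an $R$-linear combination of admissible staircase webs.
\end{thm}

\begin{proof}
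Let $M_m$ be the span of all staircase webs on $2m$ strands, with $M_0=R$. We first show that $\bigoplus_mM_m$ is stable under all generators. The highest Dyck path has no interior local minimum, so Lemma \ref{lem:stable} gives stability under vertices.

Stability under adding a cup on the far right follows. By \eqref{eq:rot} with $k^\vee=0$, a cup in any other position is obtained from one on the far right by applying vertices.

By \eqref{eq:caprot} with $k=0$, it similarly suffices to treat a cap on the last two strands. For $m=1$ it gives a circle. For $m\ge2$ we have
\[
M_m=X_mX_{m+1}\cdots X_{2m-2}(M_{m-1}\ot\cu).
\]
The cap commutes with all of these vertices except those in $X_{2m-2}$. By \eqref{eq:caprot}, \eqref{eq:mono} and \eqref{eq:zig}, each $(1\ot\ca)(X^{(k)}\ot1)(1\ot\cu)$ is a scalar. So the result lies in $M_{m-1}$. Hence staircase webs span.

Next, fix a linear extension of the order on boxes. Order labelings lexicographically, starting from the last box. Suppose that a box $\gamma$ covers a box $\gamma'$ and that $b=L(\gamma)$ exceeds $c=L(\gamma')$. By symmetry, assume that $\gamma$ is in column $i+1$ and $\gamma'$ is in column $i$. Let $h$ correspond to the ideal generated by $\gamma$, and remove $\gamma$ and $\gamma'$ to get $h''$. Then $h''$ is increasing at $i+1$.

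The part of $W(L,\chi)$ under $h$ is $X_{i+1}^{(b)}X_i^{(c)}W''$ with $W''\in M_{h''}$. By \eqref{eq:T} with $a=0$, it is a combination of terms
\[
X_{i+1}^{(x)}X_i^{(y)}X_{i+1}^{(z)}W''\qquad\text{with }x\le c<b.
\]
Lemma \ref{lem:stable} gives $X_{i+1}^{(z)}W''\in M_{h''}$. We have thus lowered the label of $\gamma$ and changed only labels below $\gamma$. By lexicographic induction, webs with $L$ order-reversing span.

Finally, suppose that $L(2r,2)=n$ and $\chi_r\ne\chi_{r+1}$. The vertex of this box has input colors $\chi_r+n$ and $\chi_{r+1}$. Its dual label is $-1$, so the web is zero.
\end{proof}

\section{Full faithfulness}\label{sec:ff}

For an $n\times2m$ array $\sigma$, put $\eta_t(i)=\sigma_{t,1}+\dots+\sigma_{t,i}$. The first $i$ columns have weight $\lambda(i)=\frac12\sum_t\eta_t(i)\varepsilon_t$. Call $\sigma$ \emph{dominant} if $\lambda(2m)=0$ and every $\lambda(i)$ is dominant. The latter condition reads $\eta_1\ge\dots\ge\eta_n\ge0$ in type $B$, and $\eta_1\ge\dots\ge\eta_{n-1}\ge|\eta_n|$ in type $D$.

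Order columns lexicographically from the top, with $-<+$. Declare $\sigma>\sigma'$ if $\sigma$ has the smaller column at the rightmost place where they differ. The \emph{leading array} of a nonzero vector is the largest one with nonzero coefficient.

\begin{lem}\label{lem:dominant}
Over any $R$, the leading array of a nonzero invariant vector is dominant.
\end{lem}

\begin{proof}
Let $\sigma$ be the leading array of the invariant vector $\xi$. Let $\xi_i\in R\ot_A S_n^{\ot i}$ be the coefficient in $\xi$ of the last $2m-i$ columns of $\sigma$. It is nonzero of weight $\lambda(i)$. We show by descending induction that $\lambda(i)$ is dominant and that every $E_t^{(k)}$ with $k\ge1$ kills $\xi_i$. This holds for $i=2m$.

Let $s$ be the $i$-th column of $\sigma$. It is the smallest last column occurring in $\xi_i$, and $E_t$ increases columns. So the coefficient of $s$ in $E_t^{(k)}\xi_i$ is a unit times $E_t^{(k)}\xi_{i-1}$, which therefore vanishes.

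If $\lambda(i-1)$ were not dominant, it would pair to $-1$ with some simple coroot $\alpha_t^\vee$, since the weights of $S_n$ are minuscule. The commutation formula for divided powers \cite[23.1.3]{Lus} would then give
\[
E_t^{(k)}F_t^{(k)}\xi_{i-1}={-1\brack k}_{q_t}\xi_{i-1}=(-1)^k\xi_{i-1}.
\]
The left side vanishes for large $k$, a contradiction.
\end{proof}

For admissible $(L,\chi)$, let $\sigma(L,\chi)$ be the array in which $\eta_t$ is the Dyck path of the ideal $\{L\ge t\}$. In type $D$ we modify the last row: each excursion of $\eta_n$ away from zero is multiplied by $(-1)^{\chi_r}$, where $r$ is any cup under that excursion. Cups $r$ and $r+1$ lie under the same excursion exactly when $L(2r,2)=n$. Hence this is well defined, and $(L,\chi)\mapsto\sigma(L,\chi)$ is a bijection from admissible pairs to dominant arrays.

\begin{lem}\label{lem:lead}
The leading array of $\varphi(W(L,\chi))$ is $\sigma(L,\chi)$, and its coefficient is a unit.
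\end{lem}

\begin{proof}
Put $n'=n$ in type $B$ and $n'=n-1$ in type $D$. A contribution to $\varphi(W(L,\chi))$ consists of an array occurring in the product of cups, followed by a set of flipped rows for each box. The initial array satisfies $\eta_t\le h_0$ for all $t$. A flip in columns $i,i+1$ changes $\eta_t(i)$ by $\pm2$ and changes no other value. By Corollary \ref{cor:flip}, the final array satisfies
\begin{equation}\label{eq:bound}
\sum_{t\le l}\eta_t(i)\le l\,h_0(i)+2\sum_j\min\big(l,L(i,j)\big)\qquad(l\le n').
\end{equation}
The array $\sigma(L,\chi)$ attains equality for all $i$ and $l$.

Conversely, suppose that equality always holds. Then the first $n'$ rows start as $h_0$. Among these rows, a box labeled $k$ flips exactly the first $\min(k,n')$, and flips them upward. In type $D$ the initial last row is determined by $\chi$. Since the number of flips has the parity of $k$, the last row is flipped exactly when $k=n$.

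So there is at most one such contribution. It exists, and ends at $\sigma(L,\chi)$, because each $\{L\ge t\}$ is an ideal and $\chi$ is admissible. In it, each vertex labeled $k$ flips exactly $k$ rows. Its coefficient is therefore a unit by Corollary \ref{cor:flip}.

Let $\sigma'\neq\sigma(L,\chi)$ be another array that occurs, and let $i$ be the rightmost column in which they differ. Both have total weight zero, so their values $\eta_t(i)$ agree. Their $i$-th columns have the same color, so the first row $t$ in which these columns differ satisfies $t\le n'$. By \eqref{eq:bound} with $l=t$ at position $i-1$, the value $\eta_t(i-1)$ is smaller for $\sigma'$. So $\sigma'$ has the larger $i$-th column, and $\sigma'<\sigma(L,\chi)$.
\end{proof}

\begin{thm}\label{thm:basis}
Let $\mathsf x$ be an object of $\Web_R(\g)$ with $2m$ strands. The admissible staircase webs with target $\mathsf x$ form an $R$-basis of $\Hom(\varnothing,\mathsf x)$. Their images form an $R$-basis of $\Hom_{\Rep_R}(R,\varphi(\mathsf x))$.
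\end{thm}

\begin{proof}
The images are independent, because they have distinct leading arrays with unit coefficients. By Lemmas \ref{lem:dominant} and \ref{lem:lead}, the leading term of any nonzero invariant can be cancelled by a multiple of one of them. So by induction they span. The webs themselves span by Theorem \ref{thm:span}, and they are independent because their images are.
\end{proof}

\section{Putting it all together}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Cups and caps reduce full faithfulness to morphisms with source $\varnothing$. For an odd number of strands, both morphism spaces vanish: the generators preserve the parity of the number of strands, and there is no vector of weight zero. For an even number, apply Theorem \ref{thm:basis}.

(2) Over $\Q(q)$, the module $S^0\ot S^\nu$ is the multiplicity-free sum of the simple modules $Y_j$ of highest weight $\varepsilon_1+\dots+\varepsilon_{n-j}$, where $0\le j\le n$ and $j=\nu$ in $\Col$. A highest weight vector of $Y_j$ consists of $n-j$ rows $(++)$ above the rank $j$ cup of color $0$. So if $k=0$ in $\Col$, then $X^{(k)}$ acts on $Y_j$ by $P_k^\nu(\theta_j)\in A$.

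Put $k_j=j-\pi(0,\nu)$. The vertex $X^{(k_j)}$ vanishes in ranks below $j$, and equals $\cu\circ\ca$ in rank $j$. Hence the matrix $\big(P_{k_j}^\nu(\theta_{j'})\big)_{j,j'}$ is triangular, with diagonal entries $d_j$. These divide $d_n$. Inverting the matrix expresses the projection onto each $Y_j$ as an $A[d_n^{-1}]$-combination of the $X^{(k_j)}$. We define $e_r$ to be this combination for $j=n-r$ and $\nu=n-r$. Here $1\le r\le n-1$ in type $B$ and $1\le r\le n-2$ in type $D$, so that $Y_{n-r}$ has highest weight $\varpi_r$.

A tensor product of two Weyl modules over $A$ has a filtration whose subquotients are Weyl modules \cite[Chapter 27]{Lus}, \cite{Kan}. Since $S^0\ot S^\nu$ is multiplicity-free, $e_r$ preserves this filtration over $A[d_n^{-1}]$. It acts by $1$ on the subquotient of highest weight $\varpi_r$ and by $0$ on the others. Its image is therefore that Weyl module, and this remains true over $R$. Thus $\varphi$ extends to an essentially surjective functor $\Web_R^+(\g)\to\Fund_R$.

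Consider a web in $\Web_R^+(\g)$ whose boundary has only spin strands. Each $\mathsf V_r$-strand runs from a $\mathrm{pr}_r$ to an $\mathrm{in}_r$, so it can be replaced by $e_r$. Hence $\Web_R(\g)\to\Web_R^+(\g)$ is full. By (1), the extended functor is then fully faithful on products of spin objects. Every object is a retract of such a product, so the functor is an equivalence.

(3) We use the standard facts that tensor products and summands of tilting modules are tilting, and that indecomposable tilting modules are classified by their highest weights \cite{And,Par,Kan}. The rest of the argument is as in \cite[\S1.5]{BER}. The spin modules are minuscule, hence tilting. By (2), every fundamental Weyl module is a summand of a product of spin modules. The indecomposable tilting module of highest weight $\sum a_i\varpi_i$ is a summand of the corresponding product of fundamental modules. Now apply (1).
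\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
First let $r=0$, so that $b=a+c$. We must show that $\Delta(a,b,c)=\nabla(c,b,a)$. Both sides lie in $\Ui_{b,b}$, so by Proposition \ref{prop:coeff} we may compare them in rank $b$. There $X^{(b)}=\cu\circ\ca$ and $a^\vee=c$. By \eqref{eq:rot} and \eqref{eq:caprot},
\[
X_1^{(a)}(1\ot\cu)(1\ot\ca)X_1^{(c)}=X_2^{(c)}(\cu\ot1)(\ca\ot1)X_2^{(a)},
\]
as required.

Now fix $a,c$ and descend from $b\geq1$ to $b-1$. By Lemma \ref{lem:H}, the matrices \eqref{eq:beta} define a homomorphism $\Ui\to\mathrm{Mat}_3(\Ui)$. Apply it to \eqref{eq:closed} and take the $(3,3)$ entry, using Lemma \ref{lem:row}. The left side becomes
\[
v^{-b}\big(\Delta(a,b,c)+q\Delta(a,b-1,c)\big).
\]
A term $\nabla(x,y,z)$ becomes
\[
v^{-x-z}\sum_{e,e'\in\{0,1\}}q^{e+e'}\nabla(x-e,y,z-e')+v^{-y}\big(\nabla(x-1,y,z-1)+q\nabla(x-1,y-1,z-1)\big).
\]
For the term indexed by $(i,j,k)$ we have $b-x-z=r-i-j$ and $b-y=k-r$. In the indexing for $b-1$, the element $\nabla(x,y,z)$ corresponds to the monomial $u_1^{i+1}u_2^{j+1}u_3^k$. Solving for $q\Delta(a,b-1,c)$ therefore gives exactly \eqref{eq:f}. This proves \eqref{eq:closed}.

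Induction using \eqref{eq:f} shows three things: $f_r$ has total degree at most $r$ in $u_1,u_2$; it has degree at most $r$ in $u_3$; and $f_r-u_2^r$ has degree less than $r$ in $u_2$. So every $\nabla(x,y,z)$ in \eqref{eq:closed} satisfies $x\le c$ and $y\ge x+z$. Taking $b=0$ gives the formula for $m_{ac}^k$.

For the last assertion, our proof of Theorem \ref{thm:main} applies unchanged once we derive \eqref{eq:T} from \eqref{eq:closed} and its mirror image. We show that $\Delta(a,b,c)$ is a combination of terms $\nabla(x,y,z)$ with $x\le c$. For $b\le a+c$ this was just noted. For $b>a+c$, the mirror relation reads
\[
\nabla(c,a+c,b-c)=\Delta(a,b,c)+\big(\text{terms }\Delta(a',b',c')\text{ with }c'<c\big).
\]
All labels on the left are at most $b\le n$, and terms with a label above $n$ vanish. Induction on $c$ finishes the proof.
\end{proof}

\begin{rem}\label{rem:conj}
In type $B$, the rung of \cite{BER} also acts on $Y_j$ by $\theta_j$. So our operators $X^{(k)}$ are the images of their divided powers. Together with their faithfulness theorem, Lemma \ref{lem:rot} proves their conjecture that a quarter turn takes $X^{(k)}$ to $X^{(n-k)}$.

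They also conjecture that each $\Delta(a,b,c)$ is a multiple of a single $\nabla(a',b',c')$ plus products of two vertices. Call a triangle \emph{reduced} if its middle label is at least the sum of the outer two. By \eqref{eq:closed} and a dimension count, the reduced triangles in $\Ui_{n,n}$, with $\Delta(a,a+c,c)$ and $\nabla(c,a+c,a)$ identified, form a basis of $\Ui_{n,n}$. They are therefore independent in rank $n$. For $n\ge4$ we have
\[
\Delta(2,3,2)=\nabla(2,4,1)+\nabla(1,4,2)+\nabla(1,3,1)+(q+q^{-1})\nabla(1,4,1).
\]
A product of two vertices is a reduced triangle with an outer label zero. A single $\nabla$ is either reduced or a combination of reduced $\Delta$'s. So an expression of the conjectured form cannot contain both $\nabla(2,4,1)$ and $\nabla(1,4,2)$, and the conjecture fails.
\end{rem}

\appendix
\section{Proofs of Lemmas \ref{lem:H} and \ref{lem:row}}\label{app}

In both types we have
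\begin{equation}\label{eq:theta}
\theta_j=w_j+v^{-1}\theta_{j-1}=w_j^{-1}+v\theta_{j-1}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:H}]
Equation \eqref{eq:theta} gives $H\circ\cu=\theta_n\cu$ by induction. Let $\tau_t$ flip row $t$ if it is active and act by zero otherwise. Let $\kappa_t$ act by $v$, $v^{-1}$ or $1$ according as row $t$ is $(+-)$, $(-+)$ or inactive. Then
\[
H=\sum_t\kappa_1\cdots\kappa_{t-1}\tau_t+\theta_0\kappa_1\cdots\kappa_n.
\]
For $t<n$, the operators $E_t,F_t$ involve only rows $t,t+1$ and commute with $\kappa_t\kappa_{t+1}$. So we need only consider $G=\tau_t+\kappa_t\tau_{t+1}$.

In these two rows, a column is one of the invariant vectors $\mathsf p=\binom++$, $\mathsf m=\binom--$, or one of $\mathsf u=\binom+-$, $\mathsf d=\binom-+$, which span the two-dimensional representation. The operator $G$ exchanges the two columns if exactly one of them is invariant. It kills $\mathsf{pp},\mathsf{mm},\mathsf{uu},\mathsf{dd}$, and
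\[
G(\mathsf{pm})=vG(\mathsf{mp})=\mathsf{du}+v\,\mathsf{ud},\qquad G(\mathsf{ud})=vG(\mathsf{du})=v\,\mathsf{pm}+\mathsf{mp}.
\]
The vector $\mathsf{du}+v\,\mathsf{ud}$ is invariant, and $G$ kills $F_t(\mathsf{uu})=\mathsf{du}-v^{-1}\mathsf{ud}$. So $G$ is an intertwiner. The same invariant vector and the identity $w_j=vw_{j-1}$ show that $E_t,F_t$ kill $\cu$.

In type $D$, changing all signs in the bottom row preserves $H$ and $\cu$, and interchanges nodes $n-1$ and $n$. In type $B$, node $n$ acts only on the bottom row. There $\tau_n+\theta_0\kappa_n-\theta_0$ is zero on inactive rows and is $\left(\begin{smallmatrix}-q&1\\1&-q^{-1}\end{smallmatrix}\right)$ on active ones. This operator kills the submodule generated by $(++)$, and its image is spanned by the invariant vector $w_1(+-)+(-+)$. So $H$ and $\cu$ are intertwiners. So is $\ca$, since it is determined from $\cu$ by \eqref{eq:zig}.

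Put $\Sigma=H_1'^2H_2'-[2]H_1'H_2'H_1'+H_2'H_1'^2$. Multiplying out gives
\[
\beta_1^2\beta_2-[2]\beta_1\beta_2\beta_1+\beta_2\beta_1^2=
\begin{pmatrix}v^2\Sigma+(1-v^2)H_2'&0&0\\0&v^{-1}\Sigma+(v-v^{-1})H_2'&1\\0&1&v^{-1}\Sigma\end{pmatrix},
\]
which equals $\beta_2$ when $\Sigma=H_2'$. Reversing the order of the basis and inverting $v$ gives the other relation. Top rows with two plus signs give the same matrices with $v$ inverted, and on constant top rows $H_i=H_i'$. Finally, \eqref{eq:serre} holds in rank zero because $(2-[2])\theta_0^3=\theta_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:row}]
We induct on $k$, the case $k=0$ being clear. It suffices to treat the first column, since inverting $q$ and exchanging the basis vectors gives the second.

In type $B$, multiply the column $(D_+,P_{k-1})$ by $\beta-\theta_k$. By \eqref{eq:P} and \eqref{eq:theta}, the terms in $P_{k-1}$ cancel. The two entries are
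\[
v^{k+1}[k+1]P_{k+1}+v^k\big((v-1)\theta_k-q[k]\big)P_k,\qquad(v^k+v^{-1}[k])P_k.
\]
Since $(v-1)\theta_k=-q([k+1]-[k])$, this is $[k+1]$ times the claimed column for $k+1$.

In type $D$, put $\epsilon=1-\pi(k,p)$ and multiply the column by $\beta$. The second entry becomes $[k+1]P_k+\epsilon[k]P_{k-2}$. The first entry becomes
\[
\begin{cases}v^{k+1}[k+1]P_{k+1}+v^{k-1}[k]P_{k-1}&\text{if }\epsilon=1,\\
v^{k+1}[k+1](P_{k+1}+v^{-1}P_{k-1})&\text{if }\epsilon=0.\end{cases}
\]
This is $[k+1]$ times the claimed column for $k+1$, plus $\epsilon[k]$ times the column for $k-1$, as \eqref{eq:P} requires.
\end{proof}

\begin{thebibliography}{99}
\bibitem{And} H.~H. Andersen, \emph{Tensor products of quantized tilting modules}, Comm. Math. Phys. 149 (1992).
\bibitem{BW} H.~Bao and W.~Wang, \emph{A new approach to Kazhdan--Lusztig theory of type $B$ via quantum symmetric pairs}, Ast\'erisque 402 (2018).
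\bibitem{SLH} E.~Bodish, B.~Elias and D.~E.~V. Rose, \emph{Spin link homology}, arXiv:2407.00189.
\bibitem{BER} E.~Bodish, B.~Elias and D.~E.~V. Rose, \emph{Type $B$ webs}, arXiv:2607.13252.
\bibitem{BERT} E.~Bodish, B.~Elias, D.~E.~V. Rose and L.~Tatham, \emph{Type $C$ webs}, arXiv:2103.14997.
\bibitem{BRW} E.~Bodish, L.-H. Robert and E.~Wagner, \emph{MOY calculus in type $D$}, arXiv:2501.04332.
\bibitem{CKM} S.~Cautis, J.~Kamnitzer and S.~Morrison, \emph{Webs and quantum skew Howe duality}, Math. Ann. 360 (2014).
\bibitem{CIM} E.~Curtis, D.~Ingerman and J.~Morrow, \emph{Circular planar graphs and resistor networks}, Linear Algebra Appl. 283 (1998).
\bibitem{Eli} B.~Elias, \emph{Light ladders and clasp conjectures}, arXiv:1510.06840.
\bibitem{HKP} S.~Hopkins, J.~Kim and S.~Pfannerer, \emph{Cyclic sieving for staircase plane partitions via crystals and electrical networks}, arXiv:2607.14028.
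\bibitem{Kan} M.~Kaneda, \emph{Based modules and good filtrations in algebraic groups}, Hiroshima Math. J. 28 (1998).
\bibitem{KK} M.~Khovanov and G.~Kuperberg, \emph{Web bases for $\mathrm{sl}(3)$ are not dual canonical}, Pacific J. Math. 188 (1999).
\bibitem{Kup} G.~Kuperberg, \emph{Spiders for rank 2 Lie algebras}, Comm. Math. Phys. 180 (1996).
\bibitem{Lus} G.~Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.
\bibitem{MS} P.~J. McNamara and A.~Savage, \emph{The quantum spin Brauer category}, arXiv:2504.16618.
\bibitem{PPSS} J.~Pappe, S.~Pfannerer, A.~Schilling and M.~C. Simone, \emph{Promotion and growth diagrams for fans of Dyck paths and vacillating tableaux}, arXiv:2212.13588.
\bibitem{Par} J.~Paradowski, \emph{Filtrations of modules over the quantum algebra}, Proc. Sympos. Pure Math. 56, Part 2 (1994).
\bibitem{Wen} H.~Wenzl, \emph{Dualities for spin representations}, arXiv:2005.11299.
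\bibitem{Wes} B.~W. Westbury, \emph{Invariant tensors for the spin representation of $\mathfrak{so}(7)$}, arXiv:math/0601209.
\end{thebibliography}

\end{document}
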